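\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[T1]{fontenc}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb{R})}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lead}{in}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
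\newtheorem*{convention}{Convention}

\title{Rank One Affine Manifolds and Real Multiplication in Genus at Least $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In genus two, eigenforms for real multiplication fill out $\GL$-orbit closures that are larger than a single orbit. We prove that this happens in no higher genus: for $g\geq 3$, a rank one orbit closure in any stratum of genus $g$ whose field of definition has degree $g$ is a Teichm\"uller curve. Apart from Teichm\"uller curves, this completes the classification of algebraically primitive orbit closures in prime genus and in genus four.
\end{abstract}

\tableofcontents

\section{Introduction}

By \cite{EM, EMM}, the closure of every $\GL$-orbit in a stratum of Abelian differentials is an affine manifold, and by \cite{Fil2} it is an algebraic variety. Two invariants of an affine manifold $\cM$, its rank and its field of definition $\bk(\cM)$, were introduced in \cite{Wri1, Wri2}. In genus $g$ they satisfy
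$$\text{Rank}(\cM)\cdot[\bk(\cM):\bQ]\leq g,$$
and $\cM$ is called \emph{algebraically primitive} when equality holds. In rank one, equality means that every surface in $\cM$ is an eigenform for real multiplication on its entire Jacobian.

Examples beyond closed orbits were found in genus two \cite{Cal, McM1}. There the whole locus of eigenforms for a real quadratic order is invariant. It meets $\cH(1,1)$ in complex dimension three, one more than the dimension of an orbit, and the extra direction moves one zero relative to the other. In higher genus the locus of eigenforms need not be invariant \cite{McM1}, but it could still contain invariant pieces larger than a closed orbit. We show that it never does. Surfaces have no marked points in this paper.

\begin{theorem}
\label{MainThm}
Let $\cM$ be a rank one affine manifold in a stratum of genus $g\geq 3$. If $[\bk(\cM):\bQ]=g$, then $\cM$ is a Teichm\"uller curve.
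\end{theorem}

It was proven in \cite{EFW} that each genus $g\geq3$ contains only finitely many such manifolds, following finiteness results for Teichm\"uller curves in \cite{BM, MaW, BHM}. Theorem \ref{MainThm} is trivial in minimal strata. It was known in hyperelliptic components by Apisa \cite{Api}, and in $\cH(3,1)$ and $\cH^{odd}(2,2)$ by Ygouf \cite{Ygo}. To our knowledge it was open in every other component, including $\cH(2,1,1)$ and $\cH(1,1,1,1)$. Apisa and Aulicino \cite[\S 1]{AA} ask for a classification of the three-dimensional examples that are cylinder rigid, singling out genus three, and they identify this as the obstacle to extending their results in higher rank. Theorem \ref{MainThm} answers their question up to marked points for all $g\geq 3$, with no assumption on the dimension or on cylinders.

\begin{corollary}
\label{EigenCor}
Let $(X,\omega)$ have genus $g\geq3$. If every point in its $\GL$-orbit is an eigenform for real multiplication by a field of degree $g$, then $(X,\omega)$ is a Veech surface.
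\end{corollary}

Algebraically primitive manifolds with rational and quadratic field of definition were classified in \cite{MiW} and \cite{AA}, respectively. Combining these works with Theorem \ref{MainThm} gives the following.

\begin{corollary}
\label{PrimeCor}
Let $g$ be prime or equal to four. An algebraically primitive affine manifold in genus $g$ is a Teichm\"uller curve, a component of a stratum, a hyperelliptic locus, an eigenform locus in $\cH(1,1)$, or the $(1,1,1,7)$-locus of \cite{EMMW}.

If $g$ is an odd prime and $(X,\omega)$ has an affine pseudo-Anosov map with trace field of degree $g$, then its orbit is closed, or dense in a component of a stratum, or dense in a hyperelliptic locus.
\end{corollary}

Theorem \ref{MainThm} says nothing about which Teichm\"uller curves occur; see \cite{Lee} for recent progress on that problem. Our proof also needs the conjugates of $\omega$ to span all holomorphic forms, so it does not answer the following.

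\begin{question}
Is there a rank one affine manifold with field of degree at least three on which the monodromy of the tautological plane is not discrete?
\end{question}

The proof rests on the real multiplication and torsion theorems of M\"oller \cite{Mol1, Mol2} and Filip \cite{Fil1, Fil2}. In \cite{BM, BHM} such conditions are examined at the cusps. We examine them where zeros collide and the Jacobian does not degenerate. Collapsing zeros along REL in a rank one manifold, in order to induct on their number, is a technique from \cite{Aul}. We also use the result of that paper that the Forni subspace vanishes on core curves of cylinders.

The first new step selects a collision. We differentiate the period matrix along a fixed REL vector and take a determinant. This gives a section $\Delta$ of a line bundle that is too negative to have holomorphic sections, so $\Delta$ must have a pole along some collision of zeros, cf. Theorem \ref{PoleExists}.

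The second step shows that no collision produces a pole. The colliding zeros are the critical points of a rational function, and the entries of the REL vector are its critical values. The torsion condition forces the Galois conjugates of the REL vector to be the values of Faber polynomials at the critical points. Real multiplication forces Grunsky coefficients to vanish. We play these two conditions against Clifford's theorem in Sections \ref{DiscSect} and \ref{ConnSect}. One collision survives, in $\cH^{odd}(2,2)$, and it is excluded by \cite{Ygo}.

\section{Outline of Results}

After fixing notation and stating the results that we quote, we deduce Theorem \ref{MainThm} from Theorems \ref{PoleExists}, \ref{NoPoleDisc} and \ref{NoPoleConn}. Each of these occupies one of the remaining sections.

\subsection{Preliminaries}

\noindent \textbf{Rank and REL:} We label the zeros $\Sigma=\{z_1,\ldots,z_n\}$ of $(X,\omega)$ and write $m_i\geq1$ for their orders. We pass to finite covers whenever convenient. An affine manifold $\cM$ is irreducible, and in period coordinates it is locally a subspace $T\subset H^1(X,\Sigma;\bC)$ defined over $\bk=\bk(\cM)$. Let $\pr$ be the projection to $H^1(X;\bC)$. The \emph{rank} of $\cM$ is $\frac12\dim\pr(T)$, and its \emph{REL space} is $R=T\cap\ker\pr$. We view $R$ as a fixed space of vectors $(v_1,\ldots,v_n)$ modulo constant vectors, and put $r=\dim R$. A \emph{Teichm\"uller curve}, or closed orbit, is a rank one manifold with $r=0$. By \cite[Thms. 1.1, 1.5]{Wri1}, $\bk$ lies in the holonomy field of every surface in $\cM$, it is the field of definition of $\pr(T)$, and the Galois conjugates of $\pr(T)$ form a direct sum.

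\medskip

\noindent \textbf{Real Multiplication and Torsion:} For an embedding $\sigma$ of $\bk$, let $T^\sigma$, $R^\sigma$ and $H_\sigma$ be the conjugates of $T$, $R$ and $\pr(T)$.

\begin{theorem}[\cite{Wri1, Fil1, Fil2}]
\label{FilipThm}
Let $\cM$ be algebraically primitive of rank one.
\begin{itemize}
\item[(a)] The field $\bk$ is totally real, and $H^1(X;\bC)=\bigoplus_\sigma H_\sigma$ is a flat, symplectically orthogonal decomposition. Each $H_\sigma$ is spanned by a holomorphic \emph{eigenform} $\omega_\sigma$ and its complex conjugate.
\item[(b)] The relative cohomology class of $\omega_\sigma$ lies in $T^\sigma$.
\end{itemize}
\end{theorem}

Part (b) is the torsion theorem \cite[Thm. 1.3]{Fil2} written in terms of periods. It says that the equations cutting out $T$ in $\pr^{-1}(H_{\id})$ hold for $\omega_\sigma$ once $\sigma$ is applied to their coefficients.

\medskip

\noindent \textbf{Derivatives of the Period Matrix:} Let $\tau_\sigma\in\bH$ be the period of the Hodge structure on $H_\sigma$. Along a Teichm\"uller disc, $\tau_{\id}$ is an isometry. The hyperbolic derivative of $\tau_\sigma$ is $|\int\omega_\sigma^2\,\overline\omega/\omega|\big/\int|\omega_\sigma|^2$, which is less than one for $\sigma\neq\id$ \cite{For}. By the Rauch formula \cite{KK}, the derivative of the period matrix along $v\in R$ is a constant multiple of
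$$B_v(\eta,\eta')=\sum_i v_i\Res_{z_i}\frac{\eta\eta'}{\omega}.$$
This is a symmetric form on $H^0(K)/\bC\omega$, where $K$ is the canonical class. It is diagonal in the basis of eigenforms, and its entries are nonzero multiples of the derivatives $\partial_v\tau_\sigma$.

\medskip

\noindent \textbf{Forni Subspace:} This is the largest invariant subbundle of $H^1$ on which the Kontsevich-Zorich cocycle preserves the Hodge norm.

\begin{lemma}[\cite{Aul} Lem. 4.4]
\label{ForniLem}
Every class in the Forni subspace of an affine manifold vanishes on the core curve of every cylinder.
\end{lemma}

\noindent \textbf{Gaps:} The \emph{index} of a holomorphic form at $p$ is one more than its order of vanishing. The $g$ indices that occur are the \emph{gaps} at $p$. The non-gaps form a semigroup, and $h^0(kp)-1$ of them lie in $[1,k]$. Clifford's theorem states that an effective special divisor $E$ has $h^0(E)\leq\frac12\deg E+1$. If $0<\deg E<2g-2$, then equality holds only if $X$ is hyperelliptic and $E$ is a sum of conjugate pairs.

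\medskip

\noindent \textbf{The Boundary:} Let $\cN$ be a complete normal variety that is finite over the closure of $\bP\cM$ in the space of multi-scale differentials \cite{BCGGM}. In rank one, $\dim\cN=r+1$. By \cite[Thm. 1.5]{BDG}, each boundary divisor is of one of two kinds. The general point of a \emph{horizontal} divisor has one level, with simple poles at all nodes. The general point of a \emph{vertical} divisor has two levels, and every node joins the top level to the lower level.

\subsection{Algebraically Primitive Manifolds with Non-trivial REL}

We need one case of Theorem \ref{MainThm} from the literature.

\begin{theorem}[\cite{Ygo} Thm. A]
\label{YgoufThm}
An affine manifold in $\cH^{odd}(2,2)$ that is not a closed orbit and has $\bk\neq\bQ$ is a component of a Prym eigenform locus. In particular, $\bk$ is quadratic.
\end{theorem}

\begin{convention}
From now on $\cM$ denotes a counterexample to Theorem \ref{MainThm}. We choose it with $g$ minimal, and then with $n$ minimal.
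\end{convention}

Let $\bE$ be the Hodge bundle over $\cN$, and let $\cL\subset\bE$ be the line spanned by $\omega$. For $v\in R$, the determinant $\Delta=\det B_v$ is a rational section of $\cL^{g-1}\otimes\det(\bE/\cL)^{-2}$, and it is regular over $\bP\cM$. We fix a general $v\in R$ with entries in $\bk$, normalized by $\sum m_iv_i=0$.

\begin{definition}
A \emph{collision divisor} is a vertical divisor along which the periods of the lower level are constant up to a common scale.
\end{definition}

\begin{theorem}
\label{PoleExists}
The section $\Delta$ has a pole along some collision divisor.
\end{theorem}

\begin{theorem}
\label{NoPoleDisc}
The section $\Delta$ has no pole along a collision divisor whose top level is disconnected.
\end{theorem}

\begin{theorem}
\label{NoPoleConn}
The section $\Delta$ has no pole along a collision divisor whose top level is connected.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{MainThm}]
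Theorems \ref{NoPoleDisc} and \ref{NoPoleConn} contradict Theorem \ref{PoleExists}, so there is no counterexample.
\end{proof}

\begin{proof}[Proof of Corollary \ref{EigenCor}]
The eigenforms make up a countable union of closed subvarieties. By analyticity, one of them contains the orbit and hence its closure. On the closure, the plane spanned by $\text{Re}\,\omega$ and $\text{Im}\,\omega$ always has a field of definition of degree $g$. There are countably many such planes, so the plane is locally constant. Thus the closure has rank one, and Theorem \ref{MainThm} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{PrimeCor}]
The degree of the field divides $g$. Degree one is covered by \cite{MiW}, degree two by \cite{AA}, and degree $g\geq3$ by Theorem \ref{MainThm}. In the second statement, the trace field is the holonomy field \cite{KS}, so the field of the orbit closure has degree $1$ or $g$. If the degree is $g$, then the rank is one. If it is $1$, then $\pr(T)$ contains all conjugates of the tautological plane, so the rank is $g$.
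\end{proof}

\section{REL Degenerations}
\label{RELSect}

\subsection{Vertical Divisors}

Fix a general point of a vertical divisor $D$. Its top level $(X^\top,\omega^\top)$ is a disjoint union of translation surfaces $(X_a,\omega_a)$, $1\leq a\leq l$. Components of the lower level are denoted by $Y$. A node $e$ joins a point $p_e\in X^\top$ to a point $q_e\in Y$, and we let $\kappa_e$ be the index of $\omega^\top$ at $p_e$. The zeros $z_i$ on $Y$ form the \emph{cluster} of $Y$. The zeros $z_i$ on $X^\top$ are called \emph{outer}.

\begin{lemma}
\label{TreeLem}
The dual graph is a tree, and each $Y$ is rational. The differential on $Y$ is $dF$ for a rational function $F$ that is not constant on the cluster.
\end{lemma}

\begin{proof}
Along a path in $\cM$ to the boundary point, $[\omega]$ converges to a class in $H_{\id}$ of positive area. Its real and imaginary parts therefore span $H_{\id}$. This class vanishes on all closed curves in the lower level, including the pinched curves. Hence so does every $H_\sigma$, and these curves are homologous to zero. This proves the first sentence and shows that there are no residues. If $F$ had at most one finite critical value, then it would be a power map, and $Y$ would be unstable.
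\end{proof}

In the plumbing coordinates of \cite{BCGGM}, a nearby surface is given by a top level, a lower level up to scale, and a parameter $u$. Put $t=u^L$, where $L=\text{lcm}(\kappa_e)$, and interpret fractional powers of $t$ as powers of $u$. Since there are no residues, the period coordinates of the surface are those of the top level, together with $t$ times the differences of critical values of each $F$. The branch of $\cM$ is cut out by the equations of $T$. Let $T_D\subset T$ consist of the classes that vanish on paths in the lower level. Along $D$, the top level fills an open subset of $T_D$, and the lower level fills an open subset of $\bP(T/T_D)$. Thus $D$ is a collision divisor exactly when $\dim T/T_D=1$.

The space $T_D$ is real and contains $[\omega^\top]$, so $\pr(T_D)=H_{\id}$. Hence $R_D=R\cap T_D$ satisfies $R/R_D=T/T_D$. As $v$ is general, $v\notin R_D$. For the next lemma, compare \cite[\S 2]{AA}.

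\begin{lemma}
\label{CompLem}
There is a subfield $\bk_0\subset\bk$ of degree $g_0=g/l$ such that each $(X_a,\omega_a)$ has genus $g_0$ and varies along $D$ in a rank one affine manifold with field $\bk_0$. For an embedding $\rho$ of $\bk_0$, let $\omega_{a,\rho}$ be the corresponding eigenform on $X_a$. If $\sigma$ extends $\rho$, then $\omega_\sigma|_{X_a}$ is a nonzero multiple of $\omega_{a,\rho}$. The $l$ forms $\omega_\sigma$ with $\sigma$ extending $\rho$ have the same span as the $l$ forms $\omega_{a,\rho}$.
\end{lemma}

\begin{proof}
The surface $(X_a,\omega_a)$ varies in an affine manifold whose tangent space is the restriction of $T_D$ \cite{Ben, CW}. Restriction maps $H_{\id}$ isomorphically to a plane $H_a\subset H^1(X_a)$. So it maps each $H_\sigma$ isomorphically to a conjugate of $H_a$, respecting Hodge structures. These conjugates span $H^1(X_a)$, so the manifold is algebraically primitive of rank one. The image of $H_\sigma$ is $H_a$ itself exactly when $\tau_\sigma$ is an isometry along the orbit of $(X^\top,\omega^\top)$. This condition does not involve $a$, so all $H_a$ have the same field of definition. The last claim follows by counting dimensions.
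\end{proof}

\subsection{Existence of a Pole}

\begin{lemma}
\label{DeltaNonzero}
The section $\Delta$ is not identically zero.
\end{lemma}

\begin{proof}
The monodromy group $\Gamma\subset\SL$ of $H_{\id}$ is Zariski dense \cite{EFW}, so it is discrete or dense. Suppose that it is discrete; we may take it to be torsion free. It is a lattice because the unit area locus of $\cM$ has a finite invariant measure. By the big Picard theorem, $\tau_{\id}:\bP\cM\to\Gamma\backslash\bH$ is algebraic. On a component of a fiber, $H_{\id}$ has trivial monodromy, hence so does each $H_\sigma$, and so each $\tau_\sigma$ is constant. The fibers have dimension $r>0$, which contradicts the Torelli theorem. Thus $\Gamma$ is dense.

If $\Delta=0$ for general $v$, then some $\tau_\sigma$ with $\sigma\neq\id$ is constant along REL leaves. The group action splits the universal cover of $\cM$ as the product of the universal cover of $\GL$ and a leaf. Hence $\tau_\sigma=f(\tau_{\id})$ for an equivariant holomorphic map $f:\bH\to\bH$. The hyperbolic derivative of $f$ is $\Gamma$-invariant, so it is a constant less than one. Comparing curvatures shows that this constant is zero. Then $H_\sigma$ lies in the Forni subspace. By Lemma \ref{ForniLem} and Galois conjugation, $\omega$ has zero period on the core curve of a cylinder, which is absurd.
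\end{proof}

\begin{proof}[Proof of Theorem \ref{PoleExists}]
Let $\lambda=c_1(\bE)$ and $\lambda_1=c_1(\cL)$. On a projective resolution of $\cN$ with normal crossing boundary, the nef bundle $\bE$ is the sum of the eigenline bundles. Hence $\lambda_1$ and $\lambda-\lambda_1$ are nef. Their intersection numbers are the integrals of the Chern forms of the Hodge metrics \cite{CKS, Kol}. The form of $\lambda_1$ is the pullback of an area form by $\tau_{\id}$. The form of $\lambda$ is positive definite at a general point by the Torelli theorem. Therefore $\lambda_1^2\lambda^{r-1}=0$ and $\lambda_1\lambda^r>0$, so
$$\text{div}(\Delta)\cdot\lambda_1\lambda^{r-1}=\big((g+1)\lambda_1-2\lambda\big)\lambda_1\lambda^{r-1}<0.$$
Thus $\Delta$ has a pole along a divisor $D$ with $D\cdot\lambda^r\geq D\cdot\lambda_1\lambda^{r-1}>0$.

On a horizontal divisor the zeros remain distinct smooth points and $\omega$ vanishes on no component, so $B_v$ is regular. Hence $D$ is vertical. Since $\lambda$ is pulled back from the Satake compactification, the Jacobian of $X^\top$ has $r$ moduli along $D$. This gives $\dim T_D\geq r+1$, so $D$ is a collision divisor.
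\end{proof}

\subsection{Expansions at a Collision}

Let $D$ be a collision divisor. We normalize the functions $F$ so that $F(z_i)=v_i$. Choose a constant $c_e$ for each node, and local coordinates $\xi_e$ at $p_e$ and $1/y_e$ at $q_e$ with
$$\omega^\top=d(\xi_e^{\kappa_e}),\qquad F=y_e^{\kappa_e}+c_e.$$
Deform the top level by moving each outer zero $z_i$ by $tv_i$ and each $p_e$ by $tc_e$. Then plumb by $\xi_e=s_ey_e$, where $s_e=t^{1/\kappa_e}$. The resulting surface has periods $[\omega^\top]+tv$. This defines an arc in $\cM$ that converges to our point of $D$.

We call $D$ \emph{stationary} if $v$ is constant on the outer zeros of each $X_a$. In this case we take all $c_e$ on $X_a$ equal to that constant, so that the top level does not move. If $X_a$ has no outer zeros, then the constant is arbitrary.

For $k\geq1$, let $\Phi_{ek}$ be the rational function on $Y$ whose only pole is $q_e$, with $\Phi_{ek}=y_e^k+O(1/y_e)$. The \emph{Grunsky coefficients} are defined by its expansion at a node $q_f\in Y$,
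$$\Phi_{ek}=\delta_{ef}\,y_f^k+\text{const}+k\sum_{j\geq1}G_{ek,fj}\,y_f^{-j}.$$
We set $G_{ek,fj}=0$ if $q_e$ and $q_f$ lie on different components. The residue theorem gives $G_{ek,fj}=G_{fj,ek}$.

Let $\eta\neq0$ be a holomorphic form on $X^\top$, and write $\eta=d\sum_k\eta_{ek}\xi_e^k$ near $p_e$. The \emph{weight} of $\eta$ is
$$w(\eta)=\min\{k/\kappa_e:\eta_{ek}\neq0\}.$$
Let $\Lambda(\eta)$ be the set of pairs $(e,k)$ attaining the minimum.

\begin{lemma}
\label{KeyLem}
Let $J$ be a set of embeddings of $\bk$. Let $\eta$ and $\eta'$ be nonzero holomorphic forms on $X^\top$ lying in $\bigoplus_{\sigma\in J}H_\sigma$ and $\bigoplus_{\sigma\notin J}H_\sigma$, respectively.
\begin{itemize}
\item[(a)] Assume that $w(\eta)<1$ or that $D$ is stationary. There is a vector $\lead(\eta)\in\sum_{\sigma\in J}R^\sigma$ that is constant on the outer zeros of each $X_a$, and on the cluster of each $Y$ equals
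$$\text{const}+\sum_{(e,k)\in\Lambda(\eta),\ q_e\in Y}\eta_{ek}\Phi_{ek}.$$
If $l=1$, then all the constants may be taken to be zero. Here $J$ may be the set of all embeddings.
\item[(b)] If $D$ is stationary, then
$$\sum_{(e,k)\in\Lambda(\eta)}\ \sum_{(f,j)\in\Lambda(\eta')}kj\,G_{ek,fj}\,\eta_{ek}\eta'_{fj}=0.$$
\item[(c)] Let $e\neq f$ be nodes of the same $Y$, with $p_e\in X_a$ and $p_f\in X_b$. If $\eta$ is supported on $X_a$ and $\eta'$ on $X_b$, then $\eta_{e1}\eta'_{f1}=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the usual plumbing expansion, cf. \cite{Yam, HN}. Treat the $s_e$ and the displacement of the top level as independent parameters. Let $\tilde\eta$ be the holomorphic form on the plumbed surface with $[\tilde\eta]-[\eta]\in H^{0,1}(X^\top)$. It depends holomorphically on the parameters. Along our arc, $\tilde\eta$ lies in $\bigoplus_{\sigma\in J}H_\sigma$. By Theorem \ref{FilipThm}, its relative class then lies in $\sum_{\sigma\in J}T^\sigma$, and its cup product with $[\eta']$ is zero.

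First suppose that the top level does not move. On the neck $e$, write
$$\tilde\eta=d\sum_{k\geq1}\big(\alpha_{ek}y_e^k+\beta_{ek}\xi_e^{-k}\big).$$
On the part of the surface coming from $Y$ we have $\tilde\eta=d\sum\alpha_{ek}\Phi_{ek}$, since the difference extends holomorphically to the sphere. On the part coming from $X^\top$ we have $\tilde\eta=\eta+\sum\beta_{fj}\psi_{fj}$. Here $\psi_{fj}$ is the differential with class in $H^{0,1}$ whose only singularity is $d\xi_f^{-j}$. Comparing Laurent coefficients gives
$$\beta_{fj}=s_f^j\sum_{e,k}k\,G_{ek,fj}\,\alpha_{ek},\qquad\alpha_{ek}=s_e^k\Big(\eta_{ek}+\sum_{f,j}(\psi_{fj})_{ek}\,\beta_{fj}\Big).$$
These relations determine the Taylor series of $\alpha$ and $\beta$ recursively. Along the arc, with $w=w(\eta)$, they give $\alpha_{ek}=\eta_{ek}s_e^k+o(t^w)$ and $\beta_{fj}=o(t^w)$.

Hence the absolute periods of $\tilde\eta$ differ from those of $\eta$ by $o(t^w)$. On each $X_a$, the same is true for the values of a primitive at the outer zeros and for its constant terms on the necks. So $t^{-w}([\tilde\eta]-[\eta])$ converges to a purely relative class of the form stated in (a). It lies in $\sum_{\sigma\in J}R^\sigma$ because the $H_\sigma$ are independent. Moving the top level changes all periods by $O(t)$, which is negligible if $w<1$.

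By the bilinear relations, the cup product of $[\tilde\eta]$ and $[\eta']$ is $\pm2\pi i\sum j\beta_{fj}\eta'_{fj}$. The coefficient of $t^{w(\eta)+w(\eta')}$ gives (b).

In (c), the cup product vanishes whenever $s_e=0$ or $s_f=0$, for any displacement of the top level, because the dual graph is a tree. It therefore equals $\pm2\pi i\,s_es_f\,(G_{e1,f1}\eta_{e1}\eta'_{f1}+o(1))$. Finally, $G_{e1,f1}\neq0$ because $\Phi_{e1}$ is a M\"obius map.
\end{proof}

\begin{lemma}
\label{PoleBound}
The section $\Delta$ has no pole along $D$ in either of the following cases.
\begin{itemize}
\item[(a)] Every $\kappa_e$ is at most two.
\item[(b)] The divisor $D$ is stationary, and there are holomorphic forms $\eta^1,\ldots,\eta^{g-1}$ on $X^\top$, independent modulo $\omega^\top$, with $\sum_i(2w(\eta^i)-1)\geq0$.
\end{itemize}
\end{lemma}

\begin{proof}
On compact subsets of $Y$ minus its nodes, $\omega=t\,dF$. In case (a) every $\tilde\eta$ is $O(t^{1/2})$ there, so all residues in $B_v$ are bounded. In case (b), $\tilde\eta\tilde\eta'/\omega=O(t^{w(\eta)+w(\eta')-1})$ there. This bounds the residues at the clusters and the integrals around the necks. By the residue theorem, it also bounds the sum of the residues at the outer zeros of each $X_a$, and these residues enter $B_v$ with the same coefficient. Thus $B_v(\tilde\eta,\tilde\eta')=O(t^{w(\eta)+w(\eta')-1})$, and the determinant is bounded.
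\end{proof}

We will need explicit formulas at a single node, which we drop from the notation. Choose a coordinate $x$ on $Y$ with $x=y+\sum_{j\geq1}a_jy^{-j}$. Then the $\Phi_k$ are the Faber polynomials of this series, $\Phi_1=x$, $\Phi_2=x^2-2a_1$, and by \cite[Ch. 4]{Dur},
\begin{equation}
\label{GrunskyEq}
\sum_{k,j}G_{kj}U^kV^j=-\log\Big(1-\sum_{k,j\geq1}a_{k+j-1}U^kV^j\Big).
\end{equation}
If $a_j$ is given degree $j+1$, then $G_{kj}$ is homogeneous of degree $k+j$. It equals $a_{k+j-1}$ plus a polynomial in the earlier coefficients. In particular,
$$G_{1j}=a_j,\qquad G_{22}=a_3+\tfrac12a_1^2,\qquad G_{24}=a_5+a_1a_3+\tfrac12a_2^2.$$

Suppose now that $Y$ has only one node. Then $F=\Phi_\kappa+\text{const}$ and $F'=\kappa\prod(x-x_i)^{m_i}$, where $x_i=x(z_i)$. Write $\tr f=\sum m_if(x_i)$, the sum being over the cluster, and $\mu_k=\tr x^k$. Traces are computed by integrating against $d\log F'=(\kappa-1)\,dy/y-d\log(dx/dy)$ around a large circle. We find that $\tr\Phi_k$ is homogeneous of degree $k$ and equals $-k(k-1)a_{k-1}$ plus a polynomial in the earlier coefficients, and that
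\begin{equation}
\label{MomentEq}
\begin{gathered}
\mu_1=0,\qquad\mu_2=2(\kappa-2)a_1,\qquad\mu_3=3(\kappa-3)a_2,\qquad\tr\Phi_2=-2a_1,\\
\mu_4=(6\kappa-16)a_1^2+4(\kappa-4)a_3,\\
\mu_6=(20\kappa-64)a_1^3+(30\kappa-132)a_1a_3+6(\kappa-6)a_5\quad\text{if }a_2=0.
\end{gathered}
\end{equation}
If $\kappa$ is odd and $a_j=0$ for all even $j\leq\kappa-3$, then $F'$ is even by homogeneity. If $a_1=1$ and $a_2=\cdots=a_{\kappa-2}=0$, then up to a constant $F$ is the Chebyshev polynomial $\Ch_\kappa$, where $\Ch_k(\zeta+\zeta^{-1})=\zeta^k+\zeta^{-k}$.

\begin{example}
Let the two zeros collide in an eigenform locus in $\cH(1,1)$, with limit in $\cH(2)$. Then $\kappa=3$ and $F=x^3-3x$. The second eigenform does not vanish at the double zero, so it has weight $1/3$, and $\Delta$ grows like $t^{-1/3}$. This is the pole that allows these loci to exist.
\end{example}

\section{Collisions with Disconnected Top Level}
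\label{DiscSect}

In this section $l\geq2$, and we prove Theorem \ref{NoPoleDisc}. Let $\kappa=\max\kappa_e$, and call a node \emph{maximal} if $\kappa_e=\kappa$. By Lemma \ref{PoleBound}(a) we may assume that $\kappa\geq3$, so $g_0\geq2$. By the index of an embedding $\rho$ of $\bk_0$ at a node $e$, we mean the index of $\omega_{a,\rho}$ at $p_e\in X_a$.

\begin{lemma}
\label{NodeLem}
There is an embedding $\rho_1\neq\id$ that is, at every node, the only embedding of index one. Each $X_a$ has one node, or is hyperelliptic with two conjugate nodes. The divisor $D$ is stationary.
\end{lemma}

\begin{proof}
Let $\rho$ have index one at a maximal node $e$, with $p_e\in X_a$. Such a $\rho$ exists because the canonical system has no base points, and $\rho\neq\id$. Near $q_e$, the vector $\lead(\omega_{a,\rho})$ is given by a M\"obius map, so it is not constant on that cluster. By linearity, the same holds for $\lead(\omega_\sigma)$ for some $\sigma$ extending $\rho$. Therefore
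\begin{equation}
\label{RSplit}
R^\sigma=R_D^\sigma+\bC\lead(\omega_\sigma).
\end{equation}
On each cluster, $\lead(\omega_\sigma)$ is thus a nonzero multiple of $v^\sigma$ plus a constant. By Lemma \ref{TreeLem} it is constant on no cluster. So every $Y$ has a maximal node at which $\rho$ has index one.

If $Y$ has several nodes, then Lemma \ref{KeyLem}(c) shows that one embedding has index one at all of them, and no other embedding has index one at any of them. Such a $Y$ exists since $l\geq2$. Hence $\rho=\rho_1$ is unique, and the first claim follows. All nodes of $X_a$ now have the same image under the canonical map, which gives the second claim.

Every $p_e$ is a zero of $\omega^\top$, so if $g_0=2$, then $X_a$ has at most one outer zero. If $g_0\geq3$, then $X_a$ varies in a Teichm\"uller curve by Lemma \ref{CompLem} and the minimality of $g$. Vectors in $R_D$ are then constant on its outer zeros, and by \eqref{RSplit} so are all vectors in $R$.
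\end{proof}

Call a node \emph{ordinary} if $2$ is a gap at $p_e$, that is, if $p_e$ is not a Weierstrass point of a hyperelliptic component. At an ordinary node, some embedding has index two.

\begin{lemma}
\label{RootsLem}
Suppose that some node is ordinary. Then all nodes are maximal, and each $Y$ has at most two nodes. If $Y$ has two nodes, then both are ordinary, and there is a coordinate $x$ on $Y$ in which the nodes are $0$ and $\infty$ and the cluster consists of roots of unity of odd order.
\end{lemma}

\begin{proof}
A node that is not ordinary is the only node of its $X_a$. By connectedness, every $Y$ has an ordinary node $e$. Let $\rho_2$ have index two at $e$. If $f$ is another node of $Y$, with $p_e\in X_a$ and $p_f\in X_b$, then Lemma \ref{KeyLem}(b) for $\omega_{a,\rho_2}$ and $\omega_{b,\rho_1}$ gives $G_{e2,f1}=0$. Placing $q_e$ at infinity, this says that $q_f$ is the critical point of the quadratic polynomial $\Phi_{e2}$. Hence $f$ is unique. We place $q_f$ at $x=0$, so that $\Phi_{e2}\in\langle1,x^2\rangle$.

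The functions $\Phi_{e\kappa_e}$ and $\Phi_{f\kappa_f}$ are the polar parts of the Laurent polynomial $F$, up to constants. Lemma \ref{KeyLem}(b) for the pairs $(\omega_a,\omega_{b,\rho_1})$ and $(\omega_b,\omega_{a,\rho_1})$ shows that $F$ has no terms $x^{\pm1}$. So the polynomial
$$Q(x)=\prod(x-x_i)^{m_i}=\text{const}\cdot x^{\kappa_f+1}F'(x)$$
has three consecutive zero coefficients below its leading term. Let $d$ be the number of points in the cluster. Clearing denominators in $Q'/Q=\sum m_i/(x-x_i)$ expresses each coefficient of $Q$ after the first as a linear combination of the preceding $d$. Hence $d\geq4$.

Let $V_\rho$ be the space of functions on the cluster spanned by the constants and the $v^\sigma$ with $\sigma$ extending $\rho$. These spaces are Galois conjugate. By Lemma \ref{KeyLem}(a), $V_{\rho_1}$ contains $x$ and $x^{-1}$. For $\sigma$ extending $\rho_1$, the restriction of $\lead(\omega_\sigma)$ is a nonconstant element of $\langle1,x,x^{-1}\rangle$, to which only maximal nodes contribute. Hence $V_{\rho_1}=\langle1,x,x^{-1}\rangle$, every $V_\rho$ has dimension three, and both nodes are maximal. If $Y$ has only one node, then it is maximal by the proof of Lemma \ref{NodeLem}.

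Now $\rho_2\neq\id$ since $\kappa\geq3$. The pair $(\omega_b,\omega_{a,\rho_2})$ shows that $F$ has no term $x^{-2}$, so $d\geq5$. Then $1,x^2,x^{-2}$ are independent on the cluster. For $\sigma$ extending $\rho_2$, the form $\omega_\sigma$ has weight $2/\kappa$. The restriction of $\lead(\omega_\sigma)$ is a nonconstant element of $\langle1,x^2,x^{-2}\rangle$, and $x^{-2}$ occurs only if $f$ is ordinary. By dimension, $f$ is ordinary and $V_{\rho_2}=\langle1,x^2,x^{-2}\rangle$.

Choose $\phi\in\text{Aut}(\bC)$ with $\phi\rho_1=\rho_2$. Then an invertible affine map sends each $(x_i^2,x_i^{-2})$ to $(\phi(x_i),\phi(x_i)^{-1})$. Five points determine a smooth conic, so this map preserves the hyperbola on which the points lie. Hence $\phi(\zeta)=\zeta^{\pm2}$ for each ratio $\zeta=x_i/x_j$. Some power $\phi^m$, $m\geq1$, fixes $\rho_1$, and the same argument gives $\phi^m(\zeta)=\zeta^{\pm1}$. Thus $\zeta^{2^m\pm1}=1$, and it remains to rescale $x$.
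\end{proof}

\begin{lemma}
\label{NoOrdinary}
No node is ordinary.
\end{lemma}

\begin{proof}
Otherwise take a $Y$ with two nodes, and keep the notation of the previous proof. The power sums $\pi_k=\sum m_ix_i^k$ satisfy $\pi_{-k}=\overline{\pi_k}$, and $\pi_{2k}$ is a Galois conjugate of $\pi_k$. So the least $h\geq1$ with $\pi_h\neq0$ is odd. If $h\geq\kappa$, then $Q=x^{2\kappa}+\text{const}$, because its middle coefficient also vanishes. This is impossible, as $-1$ is not a ratio of roots of $Q$. Hence $h<\kappa$.

After scaling $x$, the expansion at $q_e$ is therefore $x=y+a_{h-1}y^{1-h}+\cdots$ with $a_{h-1}\neq0$. The same holds for $1/x$ at $q_f$. For $0<k<h$, it follows that $\Phi_{ek}$ and $\Phi_{fk}$ are multiples of $x^k$ and $x^{-k}$, and that
$$G_{f1,e(h+1)}\neq0,\qquad G_{ek,fk}\neq0,\qquad G_{ek,e(h-k)}=a_{h-1}\neq0.$$
The forms on $X_a$ vanishing at $p_e$ are spanned by the $\omega_{a,\rho}$ with $\rho\neq\rho_1$. So the first relation and Lemma \ref{KeyLem}(b) show that $h+1$ is not a gap at $p_e$. In particular $h\geq3$. If $X_a$ had two nodes, then $1,\ldots,\kappa$ would all be gaps. So $X_a$ has one node, and likewise $X_b$. Thus $e$ and $f$ are the only nodes.

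Suppose that the smaller of the two indices of an embedding $\rho$ is $k<h$. Then $\rho$ has index $k$ at both nodes. Otherwise $V_\rho$ would be $\langle1,x^k\rangle$ or $\langle1,x^{-k}\rangle$, since $x^k$ is not constant on the cluster. By the second relation, no two embeddings share such an index. Hence each gap $k<h$ at $p_e$ is the index of exactly one eigenform. By the third relation, $k$ and $h-k$ are never both gaps. Thus $h^0((h-1)p_e)\geq(h+1)/2$, where $0<h-1<2g_0-2$. By Clifford's theorem, $e$ is not ordinary, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoPoleDisc}]
By Lemmas \ref{NodeLem} and \ref{NoOrdinary}, each $X_a$ is hyperelliptic and has a single node $e$, at a Weierstrass point. Take a basis of forms on $X_a$ that contains $\omega_a$ and has indices $1,3,\ldots,2g_0-1$. The sum of $2w-1$ over this basis is at least
$$\sum_{k\leq\kappa_e\text{ odd}}\Big(\frac{2k}{\kappa_e}-1\Big)=\frac{\kappa_e+1}{2\kappa_e}>\frac12.$$
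Omitting one $\omega_a$ from the union of these bases leaves a sum greater than $l/2-1\geq0$. Lemma \ref{PoleBound}(b) applies.
\end{proof}

\section{Collisions with Connected Top Level}
\label{ConnSect}

In this section the top level is a single surface $(X,\omega)$ of genus $g$, and we prove Theorem \ref{NoPoleConn}. It varies in an algebraically primitive manifold with fewer than $n$ zeros and REL space $R_D$. By minimality $R_D=0$, so $R=\bC v$. Every $Y$ has one node, and every $\kappa_e\geq3$. We identify the nodes with a reduced divisor $P$ of degree $N$ on $X$. We write $a_j(p)$ and $\tr_p$ for the data of the cluster at $p\in P$.

\subsection{Forms of Index One and Two}

Let $\kappa=\max\kappa_p$. Let $S$ be the nonempty set of those $\sigma$ for which $w(\omega_\sigma)=1/\kappa$.

\begin{lemma}
\label{FirstOrder}
\begin{itemize}
\item[(a)] Every $\kappa_p$ equals $\kappa$. For $\sigma\in S$, we can scale $\omega_\sigma$ so that $v_i^\sigma=(\omega_\sigma)_{p1}x_i$ on the cluster at each $p$.
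\item[(b)] The vector $v$ is injective on each cluster, has trace zero on each cluster, and vanishes at the outer zeros. In particular, $D$ is stationary.
\item[(c)] We have $a_1(p)(\omega_\sigma)_{p1}^2>0$ for $\sigma\in S$, and $\sum_im_iv_i^\sigma v_i^{\sigma'}=0$ for distinct $\sigma,\sigma'\in S$.
\item[(d)] The $\omega_\sigma$ with $\sigma\notin S$ span $H^0(K-P)$, and $|S|\leq N$.
\item[(e)] If $\eta$ has weight $k/\kappa$, then $\eta_{pk}\tr_p\Phi_k$ is independent of $p$. It is zero if there are outer zeros.
\end{itemize}
\end{lemma}

\begin{proof}
For $\sigma\in S$, the vector $\lead(\omega_\sigma)$ equals $(\omega_\sigma)_{p1}x$ on the clusters with $\kappa_p=\kappa$ and vanishes elsewhere. It is nonzero and has weighted sum zero, so it is a nonzero multiple of $v^\sigma$. Since $v$ is constant on no cluster, this proves (a) and (b).

The vectors $v^\sigma$ are real, and by \eqref{MomentEq},
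$$\tr_p(v^\sigma v^{\sigma'})=2(\kappa-2)\,a_1(p)\,(\omega_\sigma)_{p1}(\omega_{\sigma'})_{p1}.$$
Together with Lemma \ref{KeyLem}(b), this gives (c). The $v^\sigma$ with $\sigma\in S$ are therefore independent. Hence so are the restrictions of these $\omega_\sigma$ to $P$, which is (d). Finally, $\lead(\eta)$ is a constant plus a combination of conjugates of $v$, so (e) follows from (b).
\end{proof}

\begin{lemma}
\label{SecondOrder}
One of the following holds.
\begin{itemize}
\item (C1) $X$ is hyperelliptic, $P$ consists of Weierstrass points, and $|S|=N$.
\item (C2) $X$ is not hyperelliptic, there are no outer zeros, and $h^0(K-2P)=g-|S|-1$. Some eigenform $\eta$ has weight $2/\kappa$, and it can be scaled so that $\eta_{p2}=1/a_1(p)$ for all $p$.
\item (C3) $\kappa=3$ and $|S|=N=g-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $H^0(K-2P)=H^0(K-P)$. By Riemann-Roch, $h^0(2P)=2N+1-|S|\geq N+1$. The divisor $2P$ is special, so Clifford's theorem gives $|S|=N$. It also shows that either $2P$ is canonical, which is (C3), or $X$ is hyperelliptic. In the latter case, let $f$ be a function of degree two vanishing at $p\in P$. If $p$ were not a Weierstrass point, then $\omega/f^{\kappa-2}$ would lie in $H^0(K-P)$ but not in $H^0(K-2P)$. So (C1) holds.

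Otherwise some eigenform $\eta$ has weight $2/\kappa$. Since $\tr_p\Phi_2=-2a_1(p)\neq0$, Lemma \ref{FirstOrder}(e) gives all of (C2) except that $X$ is not hyperelliptic. By Lemma \ref{FirstOrder}(c), $\eta_{p2}/(\omega_\sigma)_{p1}^2$ is positive for all $p\in P$ and $\sigma\in S$. This ratio does not depend on the local coordinate. A hyperelliptic involution would preserve $P$, the zero set of $\omega$, and would reverse the sign of the ratio. So there is none.
\end{proof}

\subsection{Collisions of Two Simple Zeros}

\begin{lemma}
\label{Kappa3}
If $\kappa=3$, then $\Delta$ has no pole along $D$.
\end{lemma}

\begin{proof}
Each cluster consists of two simple zeros, at which $v$ takes values $\pm\delta_p\neq0$. Join distinct embeddings $\sigma,\sigma'$ by an edge if $\sum_p\delta_p^\sigma\delta_p^{\sigma'}\neq0$. This graph is regular because the Galois group acts transitively on it. It has an edge because $g$ nonzero real vectors in dimension $N\leq g-1$ cannot be orthogonal. By Lemma \ref{FirstOrder}(c), no edge joins two elements of $S$. Hence $|S|\leq g/2$. Since $g\geq3$, this excludes (C3).

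In case (C2), $2P$ is canonical, so $|S|=g-2$ and $g\leq4$. If $g=3$, then $P$ moves in a pencil of degree two, which is impossible. Let $g=4$, so that $N=3$ and $|S|=2$. If the cluster at $p$ is $\{\pm b_p\}$, then $a_1(p)=b_p^2$, $\delta_p=-2b_p^3$, and $\delta_p^\sigma=(\omega_\sigma)_{p1}b_p$ for $\sigma\in S$. The residue theorem for $\omega_\sigma\eta/\omega$ gives $\sum_p\delta_p^\sigma/\delta_p=0$ for $\sigma\in S$. By conjugation, at least eight ordered pairs $(\sigma,\sigma')$ satisfy $\sum_p\delta_p^\sigma/\delta_p^{\sigma'}=0$. There are only six unordered pairs, so one occurs in both orders. We obtain three real numbers with sum zero whose reciprocals also have sum zero. Their squares then have sum zero, a contradiction.

In case (C1), take the $N$ eigenforms of weight $1/3$ and $g-1-N$ forms in $H^0(K-P)$ that are independent modulo $\omega$. The latter have weight at least one. The sum in Lemma \ref{PoleBound}(b) is at least $g-1-4N/3\geq g/3-1\geq0$.
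\end{proof}

\subsection{Reduction to the Minimal Stratum}

For the rest of the paper we assume $\kappa\geq4$, and we derive a contradiction. By \eqref{MomentEq}, if $a_3=0$, then $(\kappa-1)\mu_4-\mu_2^2=2\kappa(\kappa-3)a_1^2\neq0$. Hence
\begin{equation}
\label{A3Eq}
a_3\neq0\text{ for every cluster on which }x^2\text{ is constant.}
\end{equation}
Moreover, $a_2,\ldots,a_{\kappa-2}$ cannot all vanish. Otherwise $F$ would be a rescaled Chebyshev polynomial, with $\kappa-1$ critical points and two critical values, contrary to Lemma \ref{FirstOrder}(b).

\begin{lemma}
\label{MinStratum}
We have $N=1$, and there are no outer zeros.
\end{lemma}

\begin{proof}
Assume (C1), so that $\kappa$ is odd. Let $f$ be a function of degree two with a double zero at $p\in P$. For odd $k$ with $3\leq k\leq\kappa-2$, the form $\eta=\omega/f^{(\kappa-k)/2}$ lies in $H^0(K-P)$ and has $\Lambda(\eta)=\{(p,k)\}$. Pairing it with $\omega_\sigma$, $\sigma\in S$, in Lemma \ref{KeyLem}(b) gives $a_k(p)=0$. If $N\geq2$ or there are outer zeros, then Lemma \ref{FirstOrder}(e) also gives $\tr_p\Phi_k=0$. By induction on $k$ and homogeneity, $a_{k-1}(p)=0$. Then $a_2=\cdots=a_{\kappa-2}=0$, which we have excluded.

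Assume (C2) and $N\geq2$. We have $h^0(2P)=2N-|S|$, and Clifford's inequality is strict, so $|S|=N$. Let $\eta=\omega_{\sigma_2}$ be the eigenform in (C2). Up to a constant, $\lead(\eta)$ has entries
$$\frac{x_i^2}{a_1(p)}=\sigma(\epsilon_i)\quad\text{for every }\sigma\in S,\qquad\text{where }\epsilon_i=\frac{2(\kappa-2)v_i^2}{\tr_p(v^2)}.$$
Let $\bk'\subset\bk$ be generated by the ratios of the $v_i$, so that $\epsilon_i\in\bk'$. If $\lead(\eta)$ is not constant, then its entries generate a field containing $\sigma_2(\bk')$. Comparing degrees, the $\epsilon_i$ generate $\bk'$. All $\sigma\in S$ then agree on $\bk'$, so the corresponding $v^\sigma$ are proportional. This contradicts Lemma \ref{FirstOrder}(c).

Hence every cluster is a symmetric pair, $\kappa\geq5$ is odd, and $a_3(p)\neq0$ by \eqref{A3Eq}. For $\eta'\in H^0(K-2P)$, Lemma \ref{KeyLem}(b) gives $\sum_pa_3(p)(\omega_\sigma)_{p1}\eta'_{p3}=0$ for all $\sigma\in S$. Since $|S|=N$, every $\eta'_{p3}$ vanishes. Thus $h^0(3P)=h^0(2P)+N=2N$. The strict Clifford inequality $2N<3N/2+1$ contradicts $N\geq2$.
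\end{proof}

Now $\omega$ has a single zero $p$, and $\kappa=2g-1$. Rescaling $x$ and $y$ multiplies $F$ by a constant and preserves all homogeneous relations, so we assume $a_1=1$. By Lemma \ref{FirstOrder}, the $x_i$ are then real and form a multiple of a conjugate of $v$. In particular, $a_2,\ldots,a_{\kappa-2}$ are real.

\begin{lemma}
\label{GaloisLem}
\begin{itemize}
\item[(a)] Let $k$ be a gap, and suppose that $G_{ii}\neq0$ for all gaps $i\leq k$. Then exactly one eigenform has index $k$, and $G_{kj}=0$ for all gaps $j>k$. In particular, $a_j=0$ for every gap $j>1$.
\item[(b)] Suppose that an eigenform has index $k$, and put
$$C_m=\tr\Big(\Phi_k-\frac{\tr\Phi_k}{\kappa-1}\Big)^m.$$
Then $\Phi_k$ is constant or injective on the cluster, and $C_4=\mu_4C_2^2/\mu_2^2$. If $a_2=0$, then $C_3=0$.
\end{itemize}
\end{lemma}

\begin{proof}
By induction, the forms of index at least $k$ are spanned by eigenforms. One of these has index $k$. By Lemma \ref{KeyLem}(b) and $G_{kk}\neq0$, only one does. The others span the forms of larger index, and Lemma \ref{KeyLem}(b) gives (a).

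If $\Phi_k$ is not constant on the cluster, then by Lemma \ref{KeyLem}(a) it is an affine image of a conjugate of $v$, as is $x$. Injectivity, the vanishing of the third central moment, and the rational number $\mu_4/\mu_2^2$ are preserved by affine maps and by conjugation. We use the formula for $C_4$ only when $a_3=0$, and we assert it only in that case, where rationality follows from \eqref{MomentEq}.
\end{proof}

\subsection{Non-hyperelliptic Limits}

\begin{lemma}
\label{NonHypLem}
The surface $X$ is hyperelliptic.
\end{lemma}

\begin{proof}
Suppose not. Then $2$ is a gap, $a_2=0$, and an eigenform has index two. We draw two consequences from Lemma \ref{GaloisLem}(b) with $k=2$. First, if $F'$ is even, then $x^2$ is not injective on the cluster, so it is constant. Second, if $g\geq4$, then $(a_3,a_5)\neq(0,0)$. Otherwise \eqref{MomentEq} would give $C_3=4\kappa(\kappa-5)/(\kappa-1)^2\neq0$.

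\medskip

\noindent \textit{Case 1: $g=3$.} Here $F'$ is even, so the cluster consists of two double zeros. Since $X$ is not hyperelliptic, $\cM\subset\cH^{odd}(2,2)$. This contradicts Theorem \ref{YgoufThm}.

\medskip

\noindent \textit{Case 2: $g\geq4$ and $3$ is a gap.} Then $a_3=0$, so $a_5\neq0$ and $G_{22}\neq0$. Lemma \ref{GaloisLem}(a) gives $a_4=G_{23}=0$. Since $G_{15}=G_{24}=a_5$, neither $4$ nor $5$ is a gap. The gap $\kappa$ must then be $7$ or $11$. If $\kappa=11$, then the gaps are $1,2,3,6,7,11$, so $a_6=0$ and $a_8=G_{27}=0$. In both cases $F'$ is even, which contradicts \eqref{A3Eq}.

\medskip

\noindent \textit{Case 3: $g\geq4$ and $3$ is not a gap.} Then $4$ is a gap, so $a_4=0$, and Lemma \ref{GaloisLem}(a) gives
$$G_{22}G_{24}=(a_3+\tfrac12)(a_3+a_5)=0.$$
If $g=4$, then $F'$ is even, so $F'=7(x^2-5/3)^3$. Now \eqref{MomentEq} gives $a_3=-7/9$ and $a_5=56/27$, a contradiction. If $g\geq5$, then $5$ is also a gap. So $a_5=0$ and $a_3=-1/2$. Then $\mu_2=2\kappa-4$, $\mu_4=4\kappa-8$ and $\mu_6=5\kappa+2$. Since $\kappa>6$, this violates the Cauchy-Schwarz inequality $\mu_4^2\leq\mu_2\mu_6$.
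\end{proof}

\subsection{Hyperelliptic Limits}

The gaps are now $1,3,\ldots,\kappa$, so $a_j=0$ for odd $j$ with $3\leq j\leq\kappa$. In particular, $\mu_2=2\kappa-4$ and $\mu_4=6\kappa-16$. Since $F$ is not a Chebyshev polynomial, there is a least even $h\leq\kappa-3$ with $a_h\neq0$.

Every $a_j$ is a homogeneous polynomial in $a_1,\ldots,a_{\kappa-1}$. In even degrees below $2h+2$, only powers of $a_1$ contribute. In these degrees the coefficients therefore agree with those for $y^\kappa=\Ch_\kappa(x)$, where $x=y+y^{-1}+O(y^{1-2\kappa})$. Hence $a_j=0$ for odd $j$ with $3\leq j<2h+1$, and $G_{kk}=1/k$ for $k<h$. So Lemma \ref{GaloisLem}(a) applies to all odd $k<h$.

\begin{lemma}
\label{HisTwo}
We have $h=2$ and $\kappa\geq7$.
\end{lemma}

\begin{proof}
Suppose that $4\leq h\leq\kappa-5$. For $k<j$ with $k+j=2h+2$, formula \eqref{GrunskyEq} gives $G_{kj}=a_{2h+1}+\frac{k-1}2a_h^2$. This must vanish for both $(k,j)=(h-1,h+3)$ and $(k,j)=(h-3,h+5)$, which is impossible.

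Suppose that $h=\kappa-3$, and put $k=\kappa-2$. Each gap below $k$ is the index of exactly one eigenform, and $\omega$ has index $\kappa$. So the remaining eigenform has index $k$. Up to constants, $\Phi_k=\Ch_k$ and $F=\Ch_\kappa-\frac\kappa2bx^2$ for a real $b\neq0$. Write $x_i=\zeta_i+\zeta_i^{-1}$. Then $\pm1$ and the $\zeta_i^{\pm1}$ are the roots, with multiplicity, of
$$1-b\zeta^k+b\zeta^{k+4}-\zeta^{2k+4}.$$
Since $k\geq3$ is odd, only the term $b\zeta^k$ contributes to the logarithm of this polynomial in degrees $k,2k,3k,4k$. Hence $\tr\Ch_{mk}=kb^m-1-(-1)^m$ for $1\leq m\leq4$. The traces of the first four powers of $\Ch_k$ are therefore
$$kb,\qquad kb^2+2k,\qquad kb^3+3kb,\qquad kb^4+4kb^2+6k-4.$$
Using $\mu_2=2k$ and $\mu_4=6k-4$, we obtain
$$C_4-\frac{\mu_4}{\mu_2^2}C_2^2=\Big(4k-\frac{12k^2}{(k+1)^2}-\frac{6k-4}{k+1}\Big)\Big(b^2+\frac{b^4}{4(k+1)}\Big).$$
The first factor is $7/4$ for $k=3$, and it exceeds $4k-18>0$ for $k\geq5$. This contradicts Lemma \ref{GaloisLem}(b).
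\end{proof}

\begin{lemma}
\label{HnotTwo}
The case $h=2$, $\kappa\geq7$ is impossible.
\end{lemma}

\begin{proof}
Put $c=a_2\neq0$ and $A=y+y^{-1}$. Write $x=A+E+O(y^{-\kappa-2})$, where $E=cy^{-2}+\cdots$ is the even part of the series. The odd part of $\Phi_3=x^3-3x-3c$ is $y^3+y^{-3}+3AE^2+O(y^{-\kappa})$. So $G_{33}=\frac13+c^2\neq0$. By Lemma \ref{GaloisLem}(a), an eigenform has index three, and $G_{3j}=0$ for odd $j$ with $5\leq j\leq\kappa$. The equations with $j<\kappa$ give
\begin{equation}
\label{EEq}
E=cy^{-2}(1+y^{-2})^{-1/2}+O(y^{1-\kappa}).
\end{equation}

Suppose that $\kappa\geq11$. There are no outer zeros, so the constant $c_e$ is arbitrary. Changing it changes $a_{\kappa-1}$ freely and fixes the earlier coefficients. We choose it so that the error in \eqref{EEq} is $O(y^{-\kappa-1})$. Then $G_{3\kappa}=0$ gives $a_{\kappa+2}=0$. Modulo $O(y^{-11})$, the odd part of $\Phi_5=x^5-5x^3-5cx^2+5x+\text{const}$ is
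\begin{multline*}
y^5+y^{-5}+(10A^3-15A)E^2+5AE^4-10cAE\\
=y^5+\big(1+\tfrac{45}4c^2\big)y^{-5}+5c^2\big(c^2-\tfrac18\big)y^{-7}-5c^2\big(c^2-\tfrac5{64}\big)y^{-9}.
\end{multline*}
Thus $G_{55}\neq0$, while $G_{57}$ and $G_{59}$ do not both vanish. This contradicts Lemma \ref{GaloisLem}(a).

For $\kappa=7$ and $\kappa=9$, formula \eqref{EEq} determines $F'/\kappa$. It equals, respectively,
\begin{gather*}
x^6-5x^4-4cx^3+6x^2+7cx+c^2-1,\\
x^8-7x^6-6cx^5+15x^4+22cx^3+(6c^2-10)x^2-\tfrac{63}4cx+1-4c^2.
\end{gather*}
Newton's identities give the following values, where $z=x^3-3x$.
$$\begin{array}{c|c|c}
&\kappa=7&\kappa=9\\
\hline
\tr z&12c&18c\\
\tr z^2&10+42c^2&14+72c^2\\
\tr z^3&27c+156c^3&54c+324c^3\\
\tr z^4&26+120c^2+582c^4&38+402c^2+1512c^4\\
C_4-\mu_4C_2^2/\mu_2^2&\frac{252}5c^2-\frac{756}{25}c^4&\frac{681}4c^2-\frac{783}{32}c^4
\end{array}$$
The $x_i$ are real, so the Cauchy-Schwarz inequality gives
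$$\mu_3^2\leq\mu_2\Big(\mu_4-\frac{\mu_2^2}{\kappa-1}\Big).$$
This reads $144c^2\leq280/3$ for $\kappa=7$ and $324c^2\leq189$ for $\kappa=9$. Hence $0<c^2<1$, and both entries in the last row are positive. This contradicts Lemma \ref{GaloisLem}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoPoleConn}]
If $\kappa\geq4$, then $X$ is hyperelliptic and $\omega$ has a single zero by Lemmas \ref{MinStratum} and \ref{NonHypLem}. This is excluded by Lemmas \ref{HisTwo} and \ref{HnotTwo}. Hence $\kappa=3$, and Lemma \ref{Kappa3} completes the proof.
\end{proof}

\end{document}
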